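\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}{Question}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{Step #1.}}

\title{Scattering rigidity for affine connections in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the recovery of a smooth torsion free connection in dimension $n\ge3$ from the entry and exit directions of its geodesics. We prove uniqueness up to diffeomorphism and projective change near a strictly convex boundary point, and globally when there is a strictly convex function. Travel times remove the projective change. The proof reduces the nonlinear problem exactly to an elliptic system of weighted momentum ray transforms.
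\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a smooth manifold with boundary of dimension $n\ge3$, and let $\nabla$ be a torsion free connection on $TM$, smooth up to $\p M$. In local coordinates its geodesics solve
\[
\ddot z+\Gamma(z)(\dot z,\dot z)=0,
\]
where $\Gamma(z)$ is an $\R^n$ valued symmetric bilinear form. We do not assume that $\nabla$ preserves a metric. Two connections have the same geodesics up to reparametrization exactly when
\begin{equation}\label{proj}
\Gamma_2(v,v)=\Gamma_1(v,v)+2\ell(v)v
\end{equation}
for a one-form $\ell$. They are then \emph{projectively equivalent}, and an equivalence class is a \emph{projective structure}.

Let $SM$ be the bundle of oriented directions, identified with the unit sphere bundle of an auxiliary metric. The geodesics, run at unit speed, are the orbits of a vector field $X$ on $SM$. In a chart with the Euclidean metric,
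\begin{equation}\label{X}
X=v\cdot\p_z-P_v\Gamma(v,v)\cdot\p_v,\qquad P_v=I-v\otimes v.
\end{equation}
Write $M=\{\rho\le0\}$ near $\p M$, with $d\rho\neq0$. The boundary is \emph{strictly convex} at $p$ if $\nabla^2\rho>0$ on $T_p\p M$. This condition depends only on the projective structure. A \emph{chord} is an orbit of $X$ in $SM$ with both ends over $\p M$.

The boundary measurements are described by the \emph{scattering relation} $S_\nabla$, which sends the initial point of a chord to its final point. It records positions and directions only. Alternatively, one may use the affine parameter and record, for each inward vector, the exit time and the exit velocity. We call these the \emph{lens data}. The inverse problem is to find the projective structure from $S_\nabla$, or the connection from the lens data.

For Levi-Civita connections this is the boundary and lens rigidity problem, see \cite{Mi}. Simple surfaces are boundary rigid \cite{PU}, and so are metrics close to flat ones \cite{BI}. In dimension $n\ge3$, Uhlmann and Vasy \cite{UV} inverted the X-ray transform near a strictly convex boundary point. Stefanov, Uhlmann and Vasy then proved local rigidity, and global rigidity under a convex foliation condition, first in a conformal class \cite{SUV16} and later for general metrics \cite{SUV21}. The last paper is the closest predecessor of the present one. There are also results for magnetic systems \cite{DPSU,Zh}, surveyed in \cite{JR}, and general Hamiltonian systems are studied in \cite{ES}.

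All of these works concern flows with a variational structure. Outside that class, linear transforms have been inverted for general families of curves (Zhou's appendix to \cite{UV}) and for Gaussian thermostats \cite{AZ}. On the nonlinear side, LeBrun and Mason \cite{LM} showed by twistor methods that a projective structure on $\R P^2$ with simple closed geodesics is standard. We know of no published uniqueness theorem for general smooth connections when $n\ge3$. The argument of \cite{SUV21} does not carry over directly. It fixes the diffeomorphism by normal coordinates of the metric, and it relies on travel times.

In this article we solve the problem for arbitrary smooth connections, under convexity assumptions like those of \cite{SUV21}. The starting point is an idea from the work of Sahoo and Salo \cite{SS} on polyharmonic operators, which builds on \cite{BKS}. When amplitudes solve a transport equation of higher order, they may contain powers of the ray parameter, and the data yield momentum ray transforms (MRT) in the sense of \cite{Sh}. In \cite{SS} a full set of moments determines a tensor up to trace terms. For a tensor of rank $r$ with the top moment missing, the only further loss is the $r$th derivative of a scalar function, and this is split off by a decomposition.

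The same pattern appears here. The deviation between two geodesics solves a second order transport equation, which gives two moments of a tensor of rank two. The second derivatives in the kernel come from diffeomorphisms, and the trace terms from \eqref{proj}. In place of a linear decomposition we use a nonlinear gauge. The geodesics through a point $z$ are matched with geodesics of the second connection, and $\phi(z)$ is defined as their average meeting point. This condition is itself a first moment transform over half rays, and it completes the data to an elliptic system.

We use several other known ideas. Comparing two flows by an exact linear equation is the pseudolinearization of \cite{SU}. Defining a map by averaging is in the spirit of \cite{BCG,BI}. The exponential weight and the parabolic scaling come from \cite{UV,Va}, and layer stripping from \cite{UV,SUV21}.

Section \ref{sec:main} contains the formal linearization and the main results. The local and global theorems are proved in Sections \ref{sec:local} and \ref{sec:global}, and travel times are treated in Section \ref{sec:affine}. Section \ref{sec:mrt} proves the uniqueness result for MRT on which these rest. Appendix \ref{app} shows that geodesics can be matched smoothly near tangential directions.

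\section{Linearization and main results}\label{sec:main}

We first linearize formally at the flat connection in $\R^n$. Let $\Gamma=-\e f$ with $f$ compactly supported. The geodesic arriving along the line $z+tv$ is $z+tv+\e u(t)+O(\e^2)$, where $\ddot u=f(z+tv)(v,v)$. To first order, it leaves along the same line if and only if
\begin{equation}\label{flat}
P_v\int_\R t^k f(z+tv)(v,v)\,dt=0,\qquad k=0,1.
\end{equation}
These are the first two MRT of $f$. They vanish when $f(v,v)=\p^2Y(v,v)+\ell(v)v$, with $Y$ a compactly supported vector field.

Both terms have nonlinear counterparts. The scattering relation is unchanged under \eqref{proj}. It is also unchanged under pullback by a diffeomorphism $\phi$ with
\begin{equation}\label{gauge}
\phi=\Id\quad\text{and}\quad d\phi=\Id\qquad\text{at points of }\p M.
\end{equation}

\begin{question}
Does $S_\nabla$ determine $\nabla$ up to these two transformations?
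\end{question}

Our first result gives a positive answer near a convex boundary point, using short geodesics only. We call a local diffeomorphism $\phi$ \emph{projective} if $\phi^*\nabla_2$ is projectively equivalent to $\nabla_1$.

\begin{theorem}\label{thm:local}
Let $n\ge3$, and let $\p M$ be strictly convex at $p$ for two connections $\nabla_1,\nabla_2$. Suppose that $S_{\nabla_1}=S_{\nabla_2}$ on the inward directions near $S_p\p M$. Then there is a projective diffeomorphism $\phi$ between two neighbourhoods of $p$ in $M$ which satisfies \eqref{gauge}.
\end{theorem}

In the global result the two manifolds may be different. The connections need not be close to each other, and conjugate points are allowed.

\begin{theorem}\label{thm:global}
Let $(M_j,\nabla_j)$, $j=1,2$, be compact and connected, of dimension $n\ge3$, with strictly convex boundaries. Let a neighbourhood of $\p M_1$ be identified with a neighbourhood of $\p M_2$. Assume that $\nabla_1^2h>0$ for some $h\in C^\infty(M_1)$. If $S_{\nabla_1}=S_{\nabla_2}$, then there is a projective diffeomorphism $\phi:M_1\to M_2$ satisfying \eqref{gauge}.
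\end{theorem}

It is enough that $\nabla_1^2h(v,v)>0$ for the nonzero vectors $v\in\ker dh$, since $e^{Kh}$ is then strictly convex for large $K$. So the hypothesis is projectively invariant. Nothing is assumed about the interior of $M_2$.

\begin{theorem}\label{thm:affine}
If in Theorem \ref{thm:local} or Theorem \ref{thm:global} the lens data also agree on the directions considered, then $\phi^*\nabla_2=\nabla_1$ (near $p$ in the local case).
\end{theorem}

One consequence is that curvature of a projective structure cannot be hidden in a bounded region.

\begin{corollary}\label{cor}
Let $\nabla$ be a connection on $\R^n$, $n\ge3$, equal to the standard one outside a compact set. Suppose that each geodesic arriving along an oriented line leaves along the same oriented line. Then a compactly supported diffeomorphism takes the straight lines to the geodesics of $\nabla$.
\end{corollary}

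\begin{remark}
The trajectories of a Gaussian thermostat are the geodesics of a Weyl connection \cite{Wo}. Hence Theorems \ref{thm:local} and \ref{thm:global} determine them up to diffeomorphism, with both the metric and the external field unknown. The theorems also show that metrizability can be detected from the boundary. If a connection scatters like a Riemannian metric that has a strictly convex function, then its geodesics are those of an isometric copy of that metric.
\end{remark}

\begin{remark}
Two metrics which are parallel for the same connection and agree at one point are equal. Theorem \ref{thm:affine} therefore contains a new proof of the local theorem of \cite{SUV21}, and of the global one for manifolds with a strictly convex function. We do not treat $n=2$. Nor do we settle Michel's conjecture, since a simple manifold need not have a convex foliation \cite{La}.
\end{remark}

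\section{Proof of Theorem \ref{thm:local}}\label{sec:local}

Choose coordinates $z=(x,y)\in\R\times\R^{n-1}$ with $p=0$ and $\rho=x+\kappa|y|^2$, where $\kappa>0$ is small. Write vectors as $v=(v^0,v')$, and let $X$ be the vector field \eqref{X} of $\nabla_1$. Put
\[
E=S_p\p M=\{(0,(0,\omega)):\omega\in S^{n-2}\}.
\]
For small $\kappa$, strict convexity gives
\begin{equation}\label{alpha}
\alpha(\omega):=X^2x\big|_{(0,(0,\omega))}>0 .
\end{equation}
Fix $0\le\chi\in C_c^\infty((-1,1))$, not identically zero. For small $\e\ge0$ we average over almost tangential directions:
\[
v_\e(\lambda,\omega)=\bigl(\e\lambda,\sqrt{1-\e^2\lambda^2}\,\omega\bigr),\qquad
\langle u\rangle_\e(z)=\int_{S^{n-2}}\int_\R\chi(\lambda)\,u(z,v_\e(\lambda,\omega))\,d\lambda\,d\omega .
\]
The matrix $\langle P_v\rangle_\e$ is positive definite, also for $\e=0$, because $n-1\ge2$.

The following linear result is proved in Section \ref{sec:mrt}. All functions in it are smooth up to $\p M$ and are defined for $(z,v)$ near $E$.

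\begin{proposition}\label{prop}
\begin{itemize}
\item[1.] Let $A,B$ be scalar functions of $(z,v)$, and let $\ell$ be a one-form. Suppose that on every chord near $E$ the equation
\[
X^2u+AXu+Bu=\ell(v)
\]
has a solution with $u=Xu=0$ at both ends. Then $\ell=0$ near $p$.
\item[2.] Let $A,B$ be matrix valued, and $m,u$ be $\R^n$ valued, functions of $(z,v,\e)$ for small $\e\ge0$. Assume that $m=v$ on $E$ when $\e=0$, and put $\Pi=I-(v\otimes m)/(m\cdot v)$. Let $f_\e(z)$ be an $\R^n$ valued symmetric bilinear form, smooth in $(z,\e)$. Suppose that
\begin{equation}\label{lin}
X^2u+AXu+Bu=\Pi f_\e(v,v),\qquad u=Xu=0\ \text{ over }\p M,\qquad \langle u\rangle_\e=0 .
\end{equation}
Then, near $p$, one has $f_0(v,v)=\ell(v)v$ for some one-form $\ell$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Extend both connections smoothly across $\p M$. By Lemma \ref{fold} there is a smooth map $\Psi$, from a neighbourhood of $E$ in $SM$ into $SM$, which is the identity over $\p M$ and takes chords of $\nabla_1$ to chords of $\nabla_2$. Let $\gamma^{z,v}$ be the short $\nabla_2$ geodesic through $\Psi(z,v)$, continued slightly beyond $\p M$.

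\step{1} We define the gauge. For $q$ near $0$, let $U(q;z,v)$ be the point where $\gamma^{z,v}$ meets the hyperplane through $q$ orthogonal to $v$. The intersection is transversal, so $U$ is smooth. For $z\in\p M$ we have $U(z;z,v)=z$. At $q=z=0$ we have $\p_q(U-q)=-P_v$. By the implicit function theorem, the equation
\[
\bigl\langle U(q;\cdot,\cdot)-q\bigr\rangle_\e(z)=0
\]
has a unique small solution $q=\phi_\e(z)$. It is smooth in $(z,\e)$, and $\phi_\e(z)=z$ on $\p M$. Dropping the index $\e$, we put
\[
\mathbf U(z,v)=U(\phi(z);z,v),\qquad \tilde u=\mathbf U-\phi .
\]
Then $v\cdot\tilde u=0$ and $\langle\tilde u\rangle_\e=0$, and $\tilde u=0$ over $\p M$. Along an orbit of $X$, the point $\mathbf U$ moves on a single $\nabla_2$ geodesic.

\step{2} We show that $\phi$ satisfies \eqref{gauge} and that $X\tilde u=0$ over $\p M$. Write $\phi=z+\rho b(z)$ and $\tilde u=\rho u_1$, so that $v\cdot u_1=0$ and $\langle u_1\rangle_\e=0$. Over $\p M$ the vector
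\[
X\mathbf U=v+(X\rho)(b+u_1)
\]
is tangent to $\gamma^{z,v}$ at $z$, hence parallel to $v$. Thus $P_vb+u_1=0$ where $X\rho\ne0$, and by continuity at all points over $\p M$ near $E$. Averaging gives $\langle P_v\rangle_\e b=0$. Hence $b=0$ and $u_1=0$ over $\p M$, as claimed. In particular $\phi$ is a diffeomorphism between neighbourhoods of $p$ in $M$, and $X\mathbf U\ne0$ near $E$.

\step{3} We derive the transport equation. Since $\mathbf U$ traces a reparametrized geodesic, there is a smooth function $k$ with
\begin{equation}\label{geoU}
X^2\mathbf U+\Gamma_2(\mathbf U)(X\mathbf U,X\mathbf U)=k\,X\mathbf U .
\end{equation}
Let $f=\nabla_1-\phi^*\nabla_2$ be the difference tensor, that is,
\[
f(v,v)=\Gamma_1(v,v)-(d\phi)^{-1}\bigl[\p^2\phi(v,v)+\Gamma_2(\phi)(d\phi\,v,d\phi\,v)\bigr].
\]
From \eqref{X} we get
\[
X^2\phi+\Gamma_2(\phi)(X\phi,X\phi)=-d\phi\,f(v,v)+(v\cdot\Gamma_1(v,v))\,d\phi\,v .
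\]
Subtract this from \eqref{geoU}. By Taylor's formula with integral remainder, the difference of the two $\Gamma_2$ terms is a combination of $\tilde u$ and $X\tilde u$ with smooth matrix coefficients. Also $kX\mathbf U=k\,d\phi\,v+kX\tilde u$. Therefore $u=(d\phi)^{-1}\tilde u$ satisfies
\[
X^2u+A_1Xu+B_1u=f(v,v)+k_1v,
\]
where $A_1,B_1,k_1$ are smooth in $(z,v,\e)$.

Put $m=(d\phi)^Tv$ and apply $\Pi$. This removes $k_1v$. Since $m\cdot u=0$, we have
\[
\Pi X^2u=X^2u+\frac{2Xm\cdot Xu+X^2m\cdot u}{m\cdot v}\,v .
\]
So the differential equation in \eqref{lin} holds with new smooth coefficients. The other two conditions in \eqref{lin} follow from Steps 1 and 2, because $d\phi$ does not depend on $v$. By part 2 of Proposition \ref{prop}, the map $\phi_0$ is projective near $p$.
\end{proof}

\section{Proof of Theorem \ref{thm:global}}\label{sec:global}

We begin with some preparations. For large $K$, the function $e^{K\rho}-1$ is strictly convex in a collar of $\p M_1$. Subtract a constant so that $h\le-1$, and replace $h$ in the collar by the regularized maximum of $h$ and a large multiple of $e^{K\rho}-1$. We may thus assume that $h=0$ and $dh\ne0$ on $\p M_1$, and that $h<0$ inside.

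All critical points of $h$ are nondegenerate minima. As $M_1$ is connected there is exactly one, say $o$. The level sets $\Sigma_c=\{h=c\}$, $h(o)<c\le0$, are spheres, and they give a product structure on $M_1\setminus\{o\}$. For some $c_0>0$ we have $X^2h\ge c_0$ wherever $|Xh|\le c_0$. This has three consequences for $\nabla_1$.
\begin{itemize}
\item[(a)] Every geodesic reaches $\p M_1$ in both directions after a bounded length.
\item[(b)] A geodesic crosses $\Sigma_c$ outwards at most once.
\item[(c)] Let $p\in\Sigma_c$. Every geodesic through a point of $\{h\le c\}$ close to $p$ meets $\Sigma_c$ after a short length, in at least one of the two directions.
\end{itemize}

Let $\beta_j(z,v)\in\p SM_j$ be the initial point of the $\nabla_j$ chord through $(z,v)$, when there is such a chord. By (a), $\beta_1$ is defined everywhere. Over the interior it is a smooth submersion with strictly inward values. The hypothesis says that $\beta_1=\beta_2$ over the boundary. A local diffeomorphism $\phi$ induces a map $\phi_*$ on directions. We call $\phi$ \emph{admissible} if
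\begin{equation}\label{adm}
\beta_2\circ\phi_*=\beta_1 .
\end{equation}
Admissible maps are projective. Conversely, if $\phi$ is projective and \eqref{adm} holds at one point of an orbit segment in the domain of $\phi_*$, then it holds on the whole segment.

We use the classical fact that a projective local diffeomorphism on a connected domain is determined by its $2$-jet at one point \cite[Chapter IV]{Ko}. It is also determined by its $1$-jet along a piece of hypersurface $\{\rho=0\}$. Indeed, the second derivatives of two such maps differ there by a form which equals both $b\,d\rho(v)^2$ and $\ell(v)\,d\phi\,v$, for some $b$ and $\ell$. Such a form is zero.

The next lemma shows that an admissible map cannot degenerate at a level set.

\begin{lemma}\label{ext}
Let $\phi$ be admissible on $\{h>c\}$, where $h(o)\le c<0$, and let $h(p)=c$. Then there is a diffeomorphism $\phi^p$ from a neighbourhood $O$ of $p$ into the interior of $M_2$ which equals $\phi$ on $O\cap\{h>c\}$. If $c>h(o)$, then any smooth map on $\{h\le c\}$ near $p$ which satisfies \eqref{adm} and has the same $1$-jet at $p$ as $\phi^p$ equals $\phi^p$ near $p$.
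\end{lemma}

\begin{proof}
Take $z_k\to p$ in $\{h>c\}$. After passing to a subsequence, $\phi(z_k)\to q$ and $d\phi(z_k)/|d\phi(z_k)|\to L\neq0$. By \eqref{adm} and continuity, $(q,Lv)$ lies on the $\nabla_2$ chord starting at $\beta_1(p,v)$ whenever $Lv\ne0$.

Suppose that $Lv_0=0$ for some $v_0\ne0$, and take $v$ with $Lv\neq0$. Then $\beta_1(p,v+sv_0)$ is independent of $s$. So one chord passes through $p$ infinitely often, which is impossible for a compact immersed arc. Hence $L$ is invertible. Next, a chord with strictly inward initial direction is never tangent to $\p M_2$. As $Lv$ takes all directions, $q$ is an interior point.

Fix independent directions $v_1,v_2$ in a chart at $p$. Let $\gamma_i^z(t)$ be the unit speed $\nabla_2$ geodesic starting at $\beta_1(z,v_i)$, and let $T_i$ be the time at which $\gamma_i^p$ passes through $(q,Lv_i)$. For small $\eta>0$ and $z$ near $p$, the two arcs $\gamma_i^z(t)$, $|t-T_i|\le\eta$, have independent tangents. In a chart at $q$ they therefore have a unique closest pair of points, at times $t_i(z)$ that depend smoothly on $z$. Define $\phi^p(z)=\gamma_1^z(t_1(z))$. If the two arcs meet, they meet at $\phi^p(z)$. This proves the last assertion of the lemma, once we know that $d\phi^p(p)$ is a positive multiple of $L$.

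Choose $O$ so that $|t_i-T_i|<\eta/2$ on $O$ and $O'=O\cap\{h>c\}$ is a half ball or a punctured ball. For $z\in O'$, let $T_i(z)$ be the time at which $\gamma_i^z$ passes through $\phi_*(z,v_i)$. This is continuous in $z$. If $|T_i(z)-T_i|\le\eta$ for $i=1,2$, then $T_i(z)=t_i(z)$ and $\phi(z)=\phi^p(z)$. The set of such $z$ is thus open and closed in $O'$, and it contains $z_k$ for large $k$. Hence $\phi=\phi^p$ on $O'$, and $d\phi^p(p)=\mu L$ with $\mu\ge0$.

It remains to exclude $\mu=0$. Let $H\ni q$ be a hypersurface transversal to $Lv_1$. For $(z,v)$ near $(p,v_1)$, let $R(z,v)\in H$ be the point where the $\nabla_2$ geodesic from $\beta_1(z,v)$ crosses $H$ at a time near $T_1$. The map $R$ is a submersion, because $\beta_1$ is one and the flow induces a local diffeomorphism from $\p SM_2$ to $SM_2|_H$. We have $R(p,v)=q$ for all $v$. If $\mu=0$, then also $R(z,v_1)=q+O(|z-p|^2)$ for $z\in O'$, since $\gamma_1^z$ passes through $\phi^p(z)$. This gives $dR=0$ at $(p,v_1)$, a contradiction.
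\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
\step{1} We start at the boundary. Theorem \ref{thm:local} gives a projective map satisfying \eqref{gauge} near each boundary point. By (c) it is admissible on a smaller neighbourhood. Cover $\p M_1$ by finitely many such neighbourhoods of product form, all of the same height. Each component of an overlap meets $\p M_1$, so the maps agree there. They define an admissible map on a collar.

Let $c\ge h(o)$ be the infimum of the numbers $c'$ for which this map has an admissible extension to $\{h>c'\}$. Extensions are unique, so we obtain an admissible map $\phi$ on $\{h>c\}$.

\step{2} We show that $c=h(o)$. Suppose not, let $p\in\Sigma_c$, and let $\phi^p$ be given by Lemma \ref{ext}. By continuity, $\phi^p$ satisfies \eqref{adm} over $O\cap\{h\ge c\}$. There the connection $\nabla'=(\phi^p)^*\nabla_2$ is projectively equivalent to $\nabla_1$. In particular $\Sigma_c$ is strictly convex at $p$ for both.

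Consider an almost tangential inward direction $(z,v)$ on $\Sigma_c$ near $p$. Let $(z',v')$ be the point where its $\nabla'$ orbit leaves $\{h\le c\}$. Then
\[
\beta_1(z',v')=\beta_2(\phi^p_*(z',v'))=\beta_2(\phi^p_*(z,v))=\beta_1(z,v).
\]
By (b), $(z',v')$ is also the exit point for $\nabla_1$. Theorem \ref{thm:local} now applies to $\nabla_1$ and $\nabla'$ on $\{h\le c\}$, and gives a map $\psi$ that is the identity to first order on $\Sigma_c$. By (c), $\phi^p\circ\psi$ satisfies \eqref{adm} near $p$. By Lemma \ref{ext} it equals $\phi^p$. So $\phi^p$ is admissible in a full neighbourhood of $p$.

Cover $\Sigma_c$ by finitely many product neighbourhoods of this kind, all of the same height. Each component of an overlap meets $\{h>c\}$, so the maps agree. Thus $\phi$ extends below the level $c$, a contradiction.

\step{3} By Lemma \ref{ext}, $\phi$ extends across $o$ as a local diffeomorphism, and the extension is projective by continuity. We have obtained a local diffeomorphism $M_1\to M_2$ of compact connected manifolds with boundary, hence a covering map. A point of $\p M_2$ has exactly one preimage, so $\phi$ is a diffeomorphism.
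\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{thm:global} on a large ball, with $\nabla_1$ the standard connection, $\nabla_2=\nabla$ and $h=|z|^2$. Near the boundary, $\phi$ and the identity are projective maps with the same $1$-jet along the sphere. They therefore coincide there, and $\phi$ extends by the identity.
\end{proof}

\section{Recovery of the affine parameter}\label{sec:affine}

The remaining unknown is the one-form in \eqref{proj}. For a one-form, two moments form a full set, and no gauge is left.

\begin{proof}[Proof of Theorem \ref{thm:affine}]
Replace $\nabla_2$ by $\phi^*\nabla_2$. By \eqref{gauge} this does not change the lens data, and now \eqref{proj} holds. Parametrize a chord by the auxiliary arc length $t$. Let $\tau_j(t)$ be the affine parameter of $\nabla_j$ with $\tau_j=0$ and $\tau_j'=1$ at the initial point. Then
\[
\tau_1''=k\tau_1',\qquad \tau_2''=(k+2\ell(v))\tau_2',
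\]
where $k$ is a smooth function on $SM$. In the setting of \eqref{X} it is $k=v\cdot\Gamma_1(v,v)$. The function $u=(\tau_2-\tau_1)/\tau_1'$ satisfies
\begin{equation}\label{time}
X^2u+(k-2\ell(v))Xu+(Xk-2k\ell(v))u=2\ell(v).
\end{equation}
We have $u=Xu=0$ at the initial point by definition. The same holds at the final point because the lens data agree. Part 1 of Proposition \ref{prop} gives $\ell=0$ near $p$, which is the local statement.

In the global case, suppose that $\ell\not\equiv0$. Let the maximum $c$ of $h$ on $\operatorname{supp}\ell$ be attained at $p$. Then $c>h(o)$, since the support is not a single point. A chord of $\{h\le c\}$ continues to $\p M_1$ in both directions through $\{h\ge c\}$, where \eqref{time} is homogeneous. So $u=Xu=0$ at both ends of the shorter chord. A change of auxiliary metric preserves the form of \eqref{time}, after $u$ is multiplied by a positive function. We may therefore apply Proposition \ref{prop} to $\{h\le c\}$. It shows that $\ell=0$ near $p$, a contradiction.
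\end{proof}

\section{Momentum ray transforms}\label{sec:mrt}

In this section we prove Proposition \ref{prop}. We write out part 2 and list the simplifications for part 1 at the end. We use the notation $f[v]=f(v,v)$.

Let $\V$ be the space of $\C^n$ valued quadratic forms $F=(F^0,F')$ on $\R^n$ such that
\[
\operatorname{div}'F':=\sum_{k=1}^{n-1}\p F^k/\p w^k=0 .
\]
For a linear form $\ell$ one has $\operatorname{div}'(\ell(w)w')=(n-1)\ell(w)+\ell(0,w')$, and this map is bijective on linear forms. Hence
\begin{equation}\label{trace}
F\in\V,\quad F'[w]=\ell(w)w'\quad\Longrightarrow\quad\ell=0 .
\end{equation}
Moreover, after subtracting a term $\ell_\e(v)v$, which does not change $\Pi f_\e[v]$, we may assume that $f_\e(z)\in\V$. We then have to prove that $f_0=0$ near $p$.

\subsection{The integral identities}
Extend $\nabla_1,A,B,m$ smoothly across $\p M$, and extend $u$ and $f_\e$ by zero. Let $(z(t),v(t))$ be the orbit through $(z,v)$. By \eqref{alpha}, for a small $T>0$ and all $(z,v)$ close enough to $E$, the orbit stays in the region of the hypotheses for $|t|\le T$, and
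\begin{equation}\label{convex}
x(t)\ge x+v^0t+\alpha_0t^2,\qquad |t|\le T,
\end{equation}
with $\alpha_0>0$. Since $M\subset\{x\le0\}$, we may also assume that $z(t)\notin M$ for $T/2\le|t|\le T$. Fix $\vartheta\in C_c^\infty((-T,T))$ equal to $1$ on $[-T/2,T/2]$.

By the boundary conditions in \eqref{lin}, the extended $u$ is $C^1$ along the orbit. It solves the same ordinary differential equation and vanishes near $t=\pm T$. Variation of constants from either end gives
\begin{equation}\label{mrt}
u(z,v)=\pm\int_{\R_\pm}\vartheta(t)\,t\,\W(z,v,\e,t)\,\Pi f_\e(z(t))[v(t)]\,dt ,
\end{equation}
where $\Pi$ is evaluated at $(z(t),v(t))$. Here $t\W$ is the value at time $0$ of the matrix solution of the homogeneous equation that has value $0$ and derivative $-I$ at time $t$. Thus $\W=I+t\W_1$ with $\W_1$ smooth.

The equality of the two expressions in \eqref{mrt} is the weighted form of \eqref{flat}. The condition $\langle u\rangle_\e=0$ says that an average of first moments over half rays vanishes.

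\subsection{Rescaling}
Let $\e>0$ and $D=\operatorname{diag}(\e^{-1},1,\dots,1)$, and put
\[
F(z)[w]=Df_\e(z)[D^{-1}w].
\]
Then $F(z)\in\V$ and $\e^2|f_\e|\lesssim|F|\lesssim\e^{-1}|f_\e|$. Take $v=v_\e(\lambda,\omega)$ with $|\lambda|<1$, and $t=\e s$. Define
\[
w=Dv(t),\qquad Z=\Bigl(\frac{x(t)-x}{\e^2},\frac{y(t)-y}{\e}\Bigr)=sV,
\]
and let $K:\V\to\C^n$ be the linear map
\[
KF=(D\W D^{-1})(D\Pi D^{-1})F[w].
\]
By Taylor's formula there are smooth functions $b_0,b_1,b'$ of $(z,v,t)$ such that
\begin{equation}\label{wV}
w=(\lambda+sb_0,\,v'(t)),\qquad V=(\lambda+sb_1,\,v'+tb').
\end{equation}
We also have
\[
D\W D^{-1}=I+s\,(\e D\W_1D^{-1}),\qquad D\Pi D^{-1}=I-\frac{w\otimes D^{-1}m}{m\cdot v(t)} .
\]
So $w,V,K$ are polynomials in $s$ whose coefficients are smooth functions of $(z,\e,\lambda,\omega,\e s)$, down to $\e=0$. In particular they are \emph{tempered}: on $|\e s|\le T$, each of their derivatives is bounded by a power of $\langle s\rangle$. By \eqref{convex},
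\begin{equation}\label{gauss}
Z^0\ge-|s|+\alpha_0s^2 .
\end{equation}
At $z=0$ and $\e=0$, with $\alpha=\alpha(\omega)$, these functions become
\begin{equation}\label{model}
w=(\lambda+\alpha s,\omega),\qquad Z=(\lambda s+\tfrac12\alpha s^2,\,s\omega),\qquad KF=(I+sN(\omega))\,\Pi_0F[w].
\end{equation}
Here $\Pi_0c=c-(\omega\cdot c')w$, and $N(\omega)c=(\nu(\omega)\cdot c',0)$ for some smooth function $\nu$.

For $\psi\in C_c^\infty((-1,1)\times S^{n-2})$ and a $\V$ valued function $G$, define
\[
I_\psi^\pm G(z)=\pm\iint\!\int_{\R_\pm}\psi\,\vartheta(\e s)\,s\,e^{-Z^0}K\,G(z(\e s))\,ds\,d\lambda\,d\omega .
\]
If $G=e^{x/\e^2}F$, then \eqref{mrt} shows that both $I^\pm_\psi G$ equal $\e^{-2}e^{x/\e^2}\iint\psi\,Du\,d\lambda\,d\omega$. Hence, in a neighbourhood of $z=0$ independent of $\e$,
\begin{equation}\label{zero}
(I_\psi^+-I_\psi^-)(e^{x/\e^2}F)=0\quad\text{for all }\psi,\qquad I_\chi^+(e^{x/\e^2}F)=0 .
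\end{equation}
In the stretched coordinates $\hat z=(x/\e^2,y/\e)$, the operator $I_\psi^\pm$ is the left quantization of
\[
a_\psi^\pm(z,\e,\zeta)=\pm\iint\!\int_{\R_\pm}\psi\,\vartheta(\e s)\,s\,e^{i\zeta\cdot Z-Z^0}K\,ds\,d\lambda\,d\omega .
\]

\begin{lemma}\label{symbol}
Let $T$ be small enough. Then, for small $z$ and small $\e\ge0$,
\[
|\p_z^\beta\p_\e^j\p_\zeta^\gamma a_\psi^\pm|\le C_{\beta j\gamma}\langle\zeta\rangle^{-2-|\gamma|}.
\]
Moreover, uniformly for $|\zeta|=1$ and with $w=(\lambda,\omega)$,
\begin{equation}\label{limit}
\lim_{r\to\infty}r^2a^\pm_\psi(0,0,r\zeta)F=-\iint\psi\,(\zeta\cdot w\pm i0)^{-2}\,\Pi_0F[w]\,d\lambda\,d\omega .
\end{equation}
\end{lemma}

\begin{proof}
Use a partition of unity on $S^{n-2}$ and local orthonormal frames $\p_\omega$. Since $\p_sZ=w$,
\[
(s\p_sZ,\p_\lambda Z,\p_\omega Z)=sJ,\qquad J=(w,\p_\lambda V,\p_\omega V).
\]
By \eqref{wV}, $\p_\lambda V=(1+O(|t|),O(\e))$. The first components of the other columns of $J$ are $O(\langle s\rangle)$. Their remaining components form an orthogonal matrix up to $O(|t|+\e)$. Since $\e\langle s\rangle\le T+\e$, we get $|\det J|=1+O(T+\e)$. So $J^{-1}$ is tempered when $T$ and $\e$ are small.

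It follows that there are tempered combinations $Y_j$ of $s\p_s,\p_\lambda,\p_\omega$ with $Y_jZ^k=s\delta_j^k$. The operator
\[
\mathcal L=\frac{1-is\,\zeta\cdot Y}{1+s^2|\zeta|^2}
\]
fixes $e^{i\zeta\cdot Z}$. Integration by parts with $\mathcal L$ produces no boundary term at $s=0$. Each step gains a factor $\langle s\zeta\rangle^{-1}$ and loses at most a power of $\langle s\rangle$, which \eqref{gauss} absorbs.

A derivative in $\zeta$ brings down $isV$. A derivative in $z$ or $\e$ costs at most a factor $\langle s\zeta\rangle$ and a power of $\langle s\rangle$. Thus, for every $k$, the derivative in the statement is bounded by a constant times
\[
\int_0^\infty s^{1+|\gamma|}\langle s\zeta\rangle^{-k}e^{-\alpha_0s^2/2}\,ds .
\]
For large $k$ this is $O(\langle\zeta\rangle^{-2-|\gamma|})$.

For \eqref{limit}, replace $s$ by $s/r$ after the integrations by parts and use dominated convergence. The limit is the oscillatory integral with phase $s\,\zeta\cdot w$. Finally, $\pm\int_{\R_\pm}se^{is\sigma}\,ds=-(\sigma\pm i0)^{-2}$.
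\end{proof}

\subsection{Injectivity of the model transform}

\begin{lemma}\label{elliptic}
There are $\psi_1,\dots,\psi_k$ and $c>0$ such that the column
\[
a=(a_\chi^+,\ a_{\psi_1}^+-a_{\psi_1}^-,\ \dots,\ a_{\psi_k}^+-a_{\psi_k}^-)
\]
satisfies $|a(0,0,\zeta)F|\ge c\langle\zeta\rangle^{-2}|F|$ for all $\zeta\in\R^n$ and $F\in\V$.
\end{lemma}

\begin{proof}
By Lemma \ref{symbol}, the functions $\langle\zeta\rangle^2a_\psi^\pm(0,0,\zeta)$ extend continuously to the radial compactification of $\R^n$. The space $\V$ is finite dimensional. By compactness, it suffices to prove the following at each point of the compactification: if $a_\chi^+F=0$, and $a_\psi^+F=a_\psi^-F$ for all $\psi$, then $F=0$.

\step{1} We first make a scalar computation. Let $\zeta=(\xi,\eta)$ be finite and fix $\omega$. Put
\[
\sigma=i\xi-1,\qquad \Phi(\lambda)=\alpha^{-1}\bigl(\tfrac12\sigma\lambda^2+i(\eta\cdot\omega)\lambda\bigr).
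\]
By \eqref{model}, $i\zeta\cdot Z-Z^0=\Phi(\lambda+\alpha s)-\Phi(\lambda)$. For a polynomial $g(\lambda)=g_2\lambda^2+g_1\lambda+g_0$, let
\[
Q^\pm g(\lambda)=\pm\int_{\R_\pm}s\,e^{\Phi(\lambda+\alpha s)-\Phi(\lambda)}g(\lambda+\alpha s)\,ds
=\alpha^{-2}e^{-\Phi(\lambda)}\int_\lambda^{\pm\infty}(\mu-\lambda)e^{\Phi(\mu)}g(\mu)\,d\mu .
\]
We claim that
\begin{equation}\label{scalar}
Q^+g=Q^-g\ \text{ on }(-1,1)\quad\Longrightarrow\quad Q^+g\equiv\sigma^{-2}g_2,\ \text{ and }g=0\text{ if }g_2=0 .
\end{equation}
The hypothesis says that the two moments $\int e^\Phi g\,d\mu$ and $\int\mu e^\Phi g\,d\mu$ vanish. The polynomial $g_*=\alpha^2e^{-\Phi}(e^\Phi)''$ has this property. Its leading coefficient is $\sigma^2$, and $Q^\pm g_*=1$. On polynomials of degree at most one, the two moments have determinant $-\alpha\sigma^{-1}(\int e^\Phi)^2$. This is nonzero, because a complex Gaussian integral does not vanish. Hence $g=\sigma^{-2}g_2\,g_*$, and \eqref{scalar} follows.

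\step{2} Let $\zeta$ be finite. By \eqref{model}, the last $n-1$ components of $KF$ are $P_\omega F'[w]$, where $P_\omega=I-\omega\otimes\omega$ acts on $\R^{n-1}$. As $\psi$ is arbitrary, \eqref{scalar} applies for each $\omega$ to the components of
\[
g(\lambda)=P_\omega F'[(\lambda,\omega)],\qquad g_2=P_\omega F'[(1,0)].
\]
The condition $a_\chi^+F=0$ then reads $\int P_\omega\,d\omega\;F'[(1,0)]=0$. So $F'[(1,0)]=0$, and \eqref{scalar} gives $g=0$ for every $\omega$. This means that $w'\wedge F'[w]=0$ identically. Since $n-1\ge2$, we get $F'[w]=\ell(w)w'$ for a linear form $\ell$. By \eqref{trace}, $F'=0$.

Now $KF=(F^0[w],0)$. Apply \eqref{scalar} to $g(\lambda)=F^0[(\lambda,\omega)]$, whose leading coefficient does not depend on $\omega$. The condition $a_\chi^+F=0$ makes this coefficient zero. Hence $F^0=0$.

\step{3} Consider the point at infinity in the direction $\zeta$, $|\zeta|=1$. By \eqref{limit},
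\[
\Pi_0F[w]\;\delta'(\zeta\cdot w)=0\qquad\text{on the cylinder }(-1,1)\times S^{n-2}.
\]
The cylinder is transversal to the rays from the origin, so $0$ is a regular value of $\zeta\cdot w$ on it. It meets $\zeta^\perp$, because for $n\ge3$ there is a unit vector $\omega\perp\eta$. Thus the homogeneous polynomial $w\wedge F[w]=w\wedge\Pi_0F[w]$ vanishes to second order on a nonempty open subset of $\zeta^\perp$. It is therefore divisible by $(\zeta\cdot w)^2$.

Choose linear coordinates $w_1,\dots,w_n$ with $w_1=\zeta\cdot w$, and let $F_j$ be the corresponding components of $F$. In the ring $\C[w]/(w_1^2)$ we have $w_iF_j=w_jF_i$ for all $i,j$. Since $w_3$ is not a zero divisor modulo $w_2$, we get $F_2=\ell w_2$ for a linear form $\ell$. Since $w_2$ is not a zero divisor, $F_j=\ell w_j$ for all $j$. Consequently
\[
F[w]=\ell(w)w+(\zeta\cdot w)^2c,\qquad c\in\C^n .
\]
By \eqref{limit}, the condition $a_\chi^+F=0$ becomes $\iint\chi\,\Pi_0c\,d\lambda\,d\omega=0$. The last $n-1$ components give $c'=0$, and then the first gives $c^0=0$. Finally $\ell=0$ by \eqref{trace}.
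\end{proof}

\subsection{Proof of Proposition \ref{prop}}
Let $\mathcal I$ be the operator with symbol $a(z,\e,\zeta)$, and let $\mathcal I_0$ be the Fourier multiplier with symbol $a(0,0,\zeta)$. Sobolev norms are taken in the coordinates $\hat z$. We use two standard facts \cite[Section 18.1]{Ho}. First, the norm $L^2\to H^2$ of an operator with symbol in $S^{-2}_{1,0}$ is bounded by finitely many seminorms of the symbol. Second, its commutator with a function $\theta$ obeys the same bound, multiplied by finitely many sup norms of derivatives of $\theta$ of positive order.

Let $\delta>0$ be small, and let $\theta(z)$ be a cutoff with values in $[0,1]$, equal to $1$ for $|z|\le\delta$ and supported in $|z|<2\delta$. A derivative in $\hat z$ is $O(\e)$ times a derivative in $z$. Lemma \ref{symbol} therefore gives
\[
\|\theta\mathcal I\|_{L^2\to H^2}\le C+C_\delta\e,\qquad
\|\theta(\mathcal I-\mathcal I_0)\|_{L^2\to H^2}+\|[\mathcal I_0,\theta]\|_{L^2\to H^2}\le C\delta+C_\delta\e .
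\]
If $G$ is supported in $|z|\le\delta$, then
\[
\mathcal I_0G=\theta\mathcal IG-\theta(\mathcal I-\mathcal I_0)G+[\mathcal I_0,\theta]G .
\]
By Lemma \ref{elliptic} and Plancherel's theorem, $\|G\|_{L^2}\le C\|\mathcal I_0G\|_{H^2}$. Fix $\delta$ so small that the error $C\delta$ can be absorbed and \eqref{zero} holds for $|z|<2\delta$. Then for all small $\e$,
\begin{equation}\label{est}
\|G\|_{L^2}\le C\|\theta\mathcal IG\|_{H^2},\qquad\operatorname{supp}G\subset\{|z|\le\delta\}.
\end{equation}

Since $M=\{x\le-\kappa|y|^2\}$ in our chart, there is $c>0$ with $M\cap\{x\ge-c\}\subset\{|z|\le\delta\}$. Write $e^{x/\e^2}F=G_1+G_2$, where $G_1$ is the part in $\{x\ge-c\}$. By \eqref{zero}, $\theta\mathcal IG_1=-\theta\mathcal IG_2$. So \eqref{est} gives $\|G_1\|_{L^2}\le C\|G_2\|_{L^2}$. We return to the coordinates $z$, in which both sides acquire the same Jacobian factor. Since $f_\e$ is bounded uniformly in $\e$, we obtain
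\[
\|f_\e\|_{L^2(M\cap\{x\ge-c/2\})}\le C\e^{-3}e^{-c/(2\e^2)} .
\]
Letting $\e\to0$ shows that $f_0=0$ on $M\cap\{x\ge-c/2\}$. This proves part 2.

For part 1, let $\V$ be the space of scalar linear forms, and put $F(z)[w]=\ell_z(D^{-1}w)$ and $KF=\W F[w]$. Formula \eqref{mrt} holds with $\ell(v(t))$ in place of $\Pi f_\e[v(t)]$. This gives the first identity in \eqref{zero}, and we leave $a_\chi^+$ out of the column $a$. Lemma \ref{symbol} is unchanged, with $KF=F[w]$ in the model and no $\Pi_0$.

Lemma \ref{elliptic} still holds. At finite $\zeta$, the polynomial $g(\lambda)=F[(\lambda,\omega)]$ has $g_2=0$, so it vanishes by \eqref{scalar}. At infinity, $F$ is a linear form divisible by $(\zeta\cdot w)^2$, so it is zero. The argument above now gives $\ell=0$ near $p$. \qed

\appendix
\section{Matching geodesics near tangential directions}\label{app}

The length of a chord is not a smooth function on $SM$ near $E$. The next lemma shows that the chords of the two connections can nevertheless be matched smoothly. It is a variant of the fold argument in \cite{PU}. We use Whitney's theorem \cite{Wh}, in its standard form with parameters: a smooth function of $(g,s)$ which is even in $s$ is a smooth function of $(g,s^2)$.

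\begin{lemma}\label{fold}
Under the assumptions of Theorem \ref{thm:local}, there is a smooth map $\Psi$ from a neighbourhood of $E$ in $SM$ into $SM$ which is the identity over $\p M$ and maps each chord of $\nabla_1$ onto the chord of $\nabla_2$ with the same ends.
\end{lemma}

\begin{proof}
Extend the connections across $\p M$, and let $\varphi^j_t$ be their flows on directions. By strict convexity, the hypersurface $\Lambda=\{(z,v):d\rho(v)=0\}$ is transversal to both flows near $E$. Write its points as $(g,r)$, where $r=-\rho$ and $g$ lies in $\Lambda\cap\{\rho=0\}$. By Taylor's formula,
\[
\rho(\varphi_t^j(g,r))=-r+t^2c_j(g,r,t),\qquad c_j>0 .
\]
Putting $s=t\sqrt{c_j}$, we obtain two systems of coordinates $(g_j,r_j,s_j)$ near $E$. In the $j$th system the orbits of $\nabla_j$ are the lines on which $(g_j,r_j)$ is constant, and $SM=\{s_j^2\le r_j\}$.

The boundary of $SM$ has coordinates $(g_j,s_j)$, and the two ends of a chord are exchanged by $s_j\mapsto-s_j$. By hypothesis this involution is the same for $j=1,2$. So on the boundary, $g_2$ is an even and $s_2$ an odd function of $s_1$. Whitney's theorem gives smooth functions $H$ and $k$, defined for $r\ge0$, such that
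\[
g_2=H(g_1,s_1^2),\qquad s_2=s_1\,k(g_1,s_1^2).
\]
Here $k>0$, since both $s_1$ and $s_2$ are negative defining functions for the inward directions. Let $\Psi$ send the point with coordinates $(g,r,s)$ in the first system to the point with coordinates
\[
\bigl(H(g,r),\ r\,k(g,r)^2,\ s\,k(g,r)\bigr)
\]
in the second. This map is smooth on $\{s^2\le r\}$ and takes chords onto chords. On $r=s^2$ it is the identity.
\end{proof}

\begin{thebibliography}{DPSU07}

\bibitem[AZ14]{AZ} Y. M. Assylbekov and H. Zhou, \emph{Invariant distributions and tensor tomography for Gaussian thermostats}, arXiv:1410.7006.

\bibitem[BCG95]{BCG} G. Besson, G. Courtois and S. Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. 5 (1995), 731--799.

\bibitem[BI10]{BI} D. Burago and S. Ivanov, \emph{Boundary rigidity and filling volume minimality of metrics close to a flat one}, Ann. of Math. 171 (2010), 1183--1211.

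\bibitem[BKS23]{BKS} S. Bhattacharyya, V. P. Krishnan and S. K. Sahoo, \emph{Momentum ray transforms and a partial data inverse problem for a polyharmonic operator}, SIAM J. Math. Anal. 55 (2023); arXiv:2111.07610.

\bibitem[DPSU07]{DPSU} N. S. Dairbekov, G. P. Paternain, P. Stefanov and G. Uhlmann, \emph{The boundary rigidity problem in the presence of a magnetic field}, Adv. Math. 216 (2007), 535--609.

\bibitem[ES26]{ES} N. Eptaminitakis and P. Stefanov, \emph{Scattering rigidity for Hamiltonian systems with an application to Finsler geometry}, arXiv:2603.06877.

\bibitem[H\"o85]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators III}, Springer, 1985.

\bibitem[JR24]{JR} S. R. Jathar and J. Railo, \emph{Inverse problems for twisted geodesic flows}, arXiv:2410.04911.

\bibitem[Ko72]{Ko} S. Kobayashi, \emph{Transformation groups in differential geometry}, Springer, 1972.

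\bibitem[La26]{La} K. Lam, \emph{Simple manifolds need not admit strictly convex foliations}, arXiv:2611.39358.

\bibitem[LM02]{LM} C. LeBrun and L. J. Mason, \emph{Zoll manifolds and complex surfaces}, J. Differential Geom. 61 (2002), 453--535.

\bibitem[Mi81]{Mi} R. Michel, \emph{Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques}, Invent. Math. 65 (1981), 71--83.

\bibitem[PU05]{PU} L. Pestov and G. Uhlmann, \emph{Two dimensional compact simple Riemannian manifolds are boundary distance rigid}, Ann. of Math. 161 (2005), 1093--1110.

\bibitem[Sh94]{Sh} V. A. Sharafutdinov, \emph{Integral geometry of tensor fields}, VSP, Utrecht, 1994.

\bibitem[SS23]{SS} S. K. Sahoo and M. Salo, \emph{The linearized Calder\'on problem for polyharmonic operators}, J. Differential Equations 360 (2023), 407--451.

\bibitem[SU98]{SU} P. Stefanov and G. Uhlmann, \emph{Rigidity for metrics with the same lengths of geodesics}, Math. Res. Lett. 5 (1998), 83--96.

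\bibitem[SUV16]{SUV16} P. Stefanov, G. Uhlmann and A. Vasy, \emph{Boundary rigidity with partial data}, J. Amer. Math. Soc. 29 (2016), 299--332.

\bibitem[SUV21]{SUV21} P. Stefanov, G. Uhlmann and A. Vasy, \emph{Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge}, Ann. of Math. 194 (2021), 1--95.

\bibitem[UV16]{UV} G. Uhlmann and A. Vasy, \emph{The inverse problem for the local geodesic ray transform}, with an appendix by H. Zhou, Invent. Math. 205 (2016), 83--120.

\bibitem[Va20]{Va} A. Vasy, \emph{A semiclassical approach to geometric X-ray transforms in the presence of convexity}, arXiv:2012.14307.

\bibitem[Wh43]{Wh} H. Whitney, \emph{Differentiable even functions}, Duke Math. J. 10 (1943), 159--160.

\bibitem[Wo00]{Wo} M. P. Wojtkowski, \emph{W-flows on Weyl manifolds and Gaussian thermostats}, J. Math. Pures Appl. 79 (2000), 953--974.

\bibitem[Zh18]{Zh} H. Zhou, \emph{Lens rigidity with partial data in the presence of a magnetic field}, Inverse Probl. Imaging 12 (2018); arXiv:1605.06257.

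\end{thebibliography}

\end{document}
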